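\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{fullpage}
\usepackage{setspace}
\usepackage{amsmath, amssymb, amsfonts, amsthm, mathrsfs}
\usepackage{xcolor}
\usepackage{hyperref}
\hypersetup{colorlinks, linkcolor={red!50!black}, citecolor={green!50!black}, urlcolor={blue!50!black}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\scB}{\mathscr{B}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scF}{\mathscr{F}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

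\setstretch{1.27}

\title{Dense unbalanced graphs without short even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The deletion method gives $r$-uniform hypergraphs with $n$ vertices, girth greater than $g$ and $\Omega(n^{1+1/(g-1)})$ edges. We construct such hypergraphs with $\Omega(n^{1+9/(8g)})$ edges, a polynomial improvement for every $r \geq 3$ and $g \geq 10$. We also show that the cycle-complete Ramsey number $r(C_\ell,K_t)$ is at least $t^{1+9/(8\ell-6)-o(1)}$ for odd $\ell$. Both results come from a family of very unbalanced bipartite graphs of large girth, obtained from the unitary group of a division algebra.
\end{abstract}

\maketitle

\section{Introduction}

Write $\ex(n,\scF)$ for the largest number of edges in a graph on $n$ vertices with no subgraph in the family $\scF$, and let
\begin{equation*}
    \scC_{2k} := \{C_3, C_4, \dots, C_{2k}\}.
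\end{equation*}
Both $\ex(n,C_{2k})$ and $\ex(n,\scC_{2k})$ are $O(n^{1+1/k})$~\cite{BS74}, and generalized polygons attain this bound for $k \in \{2,3,5\}$. One might hope to find dense graphs of large girth inside graphs which avoid just one cycle. Conlon, Mulrenin, and Pohoata~\cite{CMP26} recently showed that this can fail even at the extremal density: every subgraph of Wenger's $C_{10}$-free graph with a positive proportion of the edges contains a $C_8$. Large girth therefore calls for constructions of its own. The classical ones, due to Lubotzky, Phillips, and Sarnak~\cite{LPS88}, Margulis~\cite{Mar88}, and Lazebnik, Ustimenko, and Woldar~\cite{LUW95}, give $\scC_{2k}$-free graphs of degree $n^{(2/3+o(1))/k}$ as $k \to \infty$, whereas a random construction only reaches $n^{1/(2k-1)}$.

These graphs are regular, while many applications need bipartite graphs in which one side has much smaller degree than the other. The extreme case is the girth problem for hypergraphs. A {\it Berge cycle} of length $j \geq 2$ consists of distinct vertices $x_1, \dots, x_j$ and distinct edges $e_1, \dots, e_j$ with $x_i, x_{i+1} \in e_i$ for all $i$, where indices are taken modulo $j$. Equivalently, it is a $C_{2j}$ in the vertex-edge incidence graph. Let $\ex_r(n,\scB_g)$ be the largest number of edges in an $r$-uniform hypergraph on $n$ vertices with no Berge cycle of length at most $g$. This function is $O(n^{1+1/\lfloor g/2 \rfloor})$, and the following analogue of Erd\H{o}s's girth conjecture says that the exponent is correct (see, for example,~\cite{SV22}).

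\begin{conjecture}
\label{conj: girth}
    For all fixed $r \geq 2$ and $g \geq 3$, $\ex_r(n,\scB_g) = n^{1+1/\lfloor g/2 \rfloor - o(1)}$.
\end{conjecture}

For $r \geq 3$, good constructions are known when $g$ is small. They come from Behrend-type sets~\cite{RS78}, from polarity graphs~\cite{LV03} and, for $g \leq 7$, from generalized hexagons and octagons. For larger $g$, the best exponent that we are aware of is the one in
\begin{equation}
\label{eq: deletion}
    \ex_r(n,\scB_g) = \Omega\big(n^{1+1/(g-1)}\big),
\end{equation}
which follows from the deletion argument of Erd\H{o}s~\cite{Erd59} and Erd\H{o}s and Hajnal~\cite{EH66}. The algebraic graphs above do not help here. When they are used as incidence graphs, they give hypergraphs of degree about $n^{2/(3g)}$, which is worse than~\eqref{eq: deletion}. Our first result improves the exponent in~\eqref{eq: deletion} for every $g \geq 10$ and all uniformities at once.

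\begin{theorem}
\label{thm: hypergraph}
    There is an absolute constant $c > 0$ such that, for all integers $r, g \geq 2$ and all sufficiently large $n$,
    \begin{equation*}
        \ex_r(n,\scB_g) \geq \frac{c}{r} \cdot n^{1+\frac{9}{8g}}.
    \end{equation*}
\end{theorem}

Our second result concerns $r(C_\ell,K_t)$, the least $n$ such that every $C_\ell$-free graph on $n$ vertices has an independent set of size $t$. For fixed odd $\ell$, this number is $O(t^{1+2/(\ell-1)})$~\cite{EFRS78}, and Spencer~\cite{Spe77} proved the lower bound $t^{1+1/(\ell-2)-o(1)}$. Conlon, Mattheus, Mubayi, and Verstra\"ete~\cite{CMMV24} improved Spencer's exponent for $\ell = 5$ and $7$. Campos, Jenssen, Michelen, Pfender, and Sahasrabudhe~\cite{CJMPS25} then raised it to $1+2/(2\ell-5)$ for all larger odd $\ell$. Both general lower bounds have exponent $1+(1+o(1))/\ell$ as $\ell \to \infty$. We increase the leading constant from $1$ to $9/8$, which improves on~\cite{CJMPS25} for every odd $\ell \geq 17$.

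\begin{theorem}
\label{thm: ramsey}
    For every fixed odd $\ell \geq 5$, as $t \to \infty$,
    \begin{equation*}
        r(C_\ell,K_t) = \Omega\left( t \cdot \Big(\frac{t}{\log^2 t}\Big)^{\frac{9}{8\ell-6}} \right).
    \end{equation*}
    Moreover, the graphs giving this bound have no odd cycle of length at most $\ell$.
\end{theorem}

Both theorems follow from our main result, a construction of unbalanced bipartite graphs without short even cycles.

\begin{theorem}
\label{thm: main}
    There is an absolute constant $C \geq 1$ with the following property. For every integer $g \geq 2$ and every prime $p \equiv 6 \pmod 7$, there is a $\scC_{2g}$-free bipartite graph with non-empty parts $X$ and $Y$ such that every vertex of $X$ has degree $p^3+1$, every vertex of $Y$ has degree $p+1$ and
    \begin{equation*}
        |X| \leq C p^{8g/3}.
    \end{equation*}
\end{theorem}

\noindent
For comparison, counting paths shows that $|X| \geq p^{2g-1}$ in any such graph, while random constructions with these degrees need $p^{4g-O(1)}$ vertices.

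The graphs are quotients of the Bruhat--Tits tree of a unitary group in three variables. Quotients of this tree have been studied for their spectral properties by Ballantine and Ciubotaru~\cite{BC11}, Ballantine et al.~\cite{BFGKMW15}, and Evra, Feigon, Maurischat, and Parzanchevski~\cite{EFMP23}, and the division algebra that we use is familiar from the theory of fake projective planes~\cite{PY07}. The idea of bounding girth through a congruence satisfied by the trace goes back to~\cite{LPS88, Mar88}. There, a matrix congruent to the identity modulo $q$ has its trace determined modulo $q^2$. In our setting, the imaginary part of the trace is divisible by $q^3$, and the division algebra ensures that it is not zero.

\section{Proof of Theorem~\ref{thm: hypergraph}}
\label{section: hypergraph}

Throughout, a prime is {\it admissible} if it is congruent to $6$ modulo $7$. By the prime number theorem for arithmetic progressions, the interval $[x/2,x]$ contains an admissible prime for all sufficiently large $x$. In this section and the next we assume Theorem~\ref{thm: main}, which is proved in Section~\ref{section: main}.

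\begin{proof}[Proof of Theorem~\ref{thm: hypergraph}]
    Let $x = (n/C)^{3/(8g)}$ and choose an admissible prime $p \in [x/2,x]$. Since $n$ is large, we may assume that $p \geq r$. By taking disjoint copies of the graph from Theorem~\ref{thm: main}, we obtain a $\scC_{2g}$-free bipartite graph $G$ with the same degrees and with $n/2 \leq |X| \leq n$.

    For each $y \in Y$, choose $\lfloor (p+1)/r \rfloor$ pairwise disjoint $r$-element subsets of its neighborhood $N(y)$. These sets will be the edges of a hypergraph on $X$. They are all distinct, since $G$ is $C_4$-free, so their number is at least
    \begin{equation*}
        |Y| \cdot \frac{p+1}{2r} = |X| \cdot \frac{p^3+1}{2r} \geq \frac{n}{4r} \cdot \frac{x^3}{8} \geq \frac{1}{32Cr} \cdot n^{1+\frac{9}{8g}}.
    \end{equation*}

    Suppose that $x_1, e_1, \dots, x_j, e_j$ is a Berge cycle with $j \leq g$, where $e_i$ was chosen inside $N(y_i)$. The edges $e_{i-1}$ and $e_i$ are distinct and share the vertex $x_i$, so $y_{i-1} \neq y_i$. Hence $x_1 y_1 x_2 y_2 \cdots x_j y_j x_1$ is a closed non-backtracking walk in $G$. Such a walk contains a cycle of length at most $2j$, which is a contradiction.
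\end{proof}

\section{Proof of Theorem~\ref{thm: ramsey}}
\label{section: ramsey}

The passage from unbalanced graphs of large girth to Ramsey graphs is due to Conlon, Mattheus, Mubayi, and Verstra\"ete~\cite{CMMV24}, building on work of Mattheus and Verstra\"ete~\cite{MV24}. We give the argument in the form that we need. It uses the following consequence of the Kleitman--Winston algorithm. All logarithms are natural.

\begin{lemma}[see {\cite[Lemma 1]{Sam15}}]
\label{lem: containers}
    Let $H$ be a graph on $n$ vertices, let $s$ and $w$ be positive integers and let $\beta \in [0,1]$ satisfy $e^{-\beta s} n \leq w$. Suppose that every set $U$ of at least $w$ vertices spans at least $\beta \binom{|U|}{2}$ edges. Then, for every $t \geq s$, $H$ has at most $\binom{n}{s} \binom{w}{t-s}$ independent sets of size $t$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm: ramsey}]
    Let $p$ be a large admissible prime. Take disjoint copies of the graph from Theorem~\ref{thm: main} with $g = \ell$ to obtain a $\scC_{2\ell}$-free bipartite graph $G$ with
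    \begin{equation*}
        \tfrac{1}{2} C p^{8\ell/3} \leq |X| \leq C p^{8\ell/3}.
    \end{equation*}
    Write $m = |X|$, $n = |Y|$ and $b = p+1$, so that $bn = (p^3+1)m$. Give each edge of $G$ an independent uniformly random sign. Define a graph $H$ on $Y$ by joining $y$ to $y'$ if they have a common neighbor $x$ for which $xy$ and $xy'$ have opposite signs.

    We first check that $H$ has no odd cycle of length at most $\ell$. A cycle of length $j \leq \ell$ in $H$ gives a closed walk of length $2j$ in $G$ along which the product of the signs is $(-1)^j$. Since $G$ is $\scC_{2\ell}$-free, the edges of this walk form a tree, so the walk uses each of them an even number of times. The product of the signs is therefore $1$, and $j$ is even.

    Next, let $w = \lceil 2m/b \rceil$ and consider a set $U \subseteq Y$ of size $w$. For each $x \in X$, choose $\lfloor |N(x) \cap U|/2 \rfloor$ disjoint pairs in $N(x) \cap U$. This gives at least $(bw-m)/2 \geq bw/4$ pairs, and they are distinct because $G$ is $C_4$-free. Each is an edge of $H$ with probability $1/2$, independently of the others. By Hoeffding's inequality, the probability that $U$ spans fewer than $bw/16$ edges is at most $e^{-bw/32}$. As $b > 32 \log n$ for large $p$, we have $n^w e^{-bw/32} < 1$. We may therefore fix the signs so that every set of size $w$ spans at least $bw/16$ edges. By averaging, every set $U$ of size at least $w$ then spans at least $\beta \binom{|U|}{2}$ edges, where $\beta = b/(8w) \leq 1$.

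    Set $s = \lceil \beta^{-1} \log n \rceil$ and $t_p = \lceil s \log n \rceil$. Then
    \begin{equation}
    \label{eq: tp}
        t_p = \Theta\Big( \frac{w \log^2 n}{b} \Big) = \Theta\big( p^{(8\ell-6)/3} \log^2 p \big),
    \end{equation}
    and $s \leq t_p \leq w/2$ for large $p$. By Lemma~\ref{lem: containers}, the number of independent sets of size $t_p$ in $H$ is at most
    \begin{equation*}
        n^s \binom{w}{t_p} \leq \Big( \frac{e^2 w}{t_p} \Big)^{t_p}.
    \end{equation*}
    Keep each vertex of $H$ independently with probability $t_p/(e^2 w)$, and then delete one vertex from each surviving independent set of size $t_p$. The expected number of vertices left is at least
    \begin{equation*}
        \frac{t_p n}{e^2 w} - 1 = \Omega(p^3 t_p).
    \end{equation*}
    Thus there is a graph on $\Omega(p^3 t_p)$ vertices with no odd cycle of length at most $\ell$ and no independent set of size $t_p$.

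    Finally, given a large integer $t$, choose the largest admissible prime $p$ with $t_p \leq t$. By~\eqref{eq: tp} and the density of admissible primes, $t_p = \Omega(t)$ and $p^3 = \Omega\big( (t/\log^2 t)^{9/(8\ell-6)} \big)$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}
\label{section: main}

We begin with the algebra. Let $\zeta = e^{2\pi i/7}$ and $L = \Q(\zeta)$. The automorphism $\sigma$ of $L$ with $\sigma(\zeta) = \zeta^2$ has order three, and its fixed field is $E = \Q(\sqrt{-7})$. The ring of integers of $E$ is $\Z[\lambda]$, where $\lambda = (-1+\sqrt{-7})/2$. Its only units are $\pm 1$, and all of its non-zero elements have absolute value at least $1$. Note that $\lambda \bar\lambda = 2$ and put $\alpha = \lambda/\bar\lambda = \lambda^2/2$.

For $x \in L$, define
\begin{equation*}
    [x] = \diag(x, \sigma x, \sigma^2 x)
    \qquad \text{and} \qquad
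    u = \begin{pmatrix} 0 & 1 & 0 \\ 0 & 0 & 1 \\ \alpha & 0 & 0 \end{pmatrix}.
\end{equation*}
Writing $A^*$ for the conjugate transpose of a matrix $A$, we have
\begin{equation*}
    u[x]u^{-1} = [\sigma x], \qquad u^3 = \alpha I, \qquad [x]^* = [\bar x], \qquad u^* = u^{-1}.
\end{equation*}
It follows that
\begin{equation*}
    \scD = \{ [x] + [y]u + [z]u^2 : x, y, z \in L \}
\end{equation*}
is a $\Q$-algebra of dimension $18$ which is closed under $A \mapsto A^*$. Applying $\sigma$ to the entries of $A \in \scD$ gives $uAu^{-1}$, so $\tr A$ and $\det A$ lie in $E$. The following standard fact is the reason for our choice of $\alpha$.

\begin{lemma}
\label{lem: division}
    Every non-zero element of $\scD$ has non-zero determinant. In particular, $\scD$ is a division algebra.
\end{lemma}

\begin{proof}
    Since $2$ has order three modulo $7$, the ideal $\lambda\Z[\zeta]$ is prime. The corresponding valuation $v$ on $L$ is invariant under $\sigma$ and satisfies $v(\alpha) = 1$. The determinant of
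    \begin{equation*}
        [x] + [y]u + [z]u^2 =
        \begin{pmatrix}
            x & y & z \\
            \alpha\, \sigma z & \sigma x & \sigma y \\
            \alpha\, \sigma^2 y & \alpha\, \sigma^2 z & \sigma^2 x
        \end{pmatrix}
    \end{equation*}
    is a sum of six terms. Those from even permutations have valuations $3v(x)$, $3v(y)+1$ and $3v(z)+2$, and the finite ones among these numbers are distinct. Each term from an odd permutation has valuation $v(x)+v(y)+v(z)+1$, which is their average. Hence, unless $x = y = z = 0$, exactly one of the six terms has the smallest valuation and the sum is non-zero. A finite-dimensional algebra without zero divisors is a division algebra.
\end{proof}

Inside $\scD$, consider
\begin{equation*}
    \scO = \{ [x] + 2[y]u + 2[z]u^{-1} : x, y, z \in \Z[\zeta] \}.
\end{equation*}
Since $(2u)^2 = \lambda^2 \cdot 2u^{-1}$ and $(2u^{-1})^2 = \bar\lambda^2 \cdot 2u$, this is a ring. It is closed under $A \mapsto A^*$, and its elements have entries in $\Z[\zeta]$. The matrices $[x]$ with $x \in \Z[\zeta]$ form a full lattice in the space of complex diagonal matrices, so $\scO$ is a full lattice in the $18$-dimensional real vector space $\Mat_3(\C)$.

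Now let $p$ be an admissible prime. The Frobenius automorphism of $L$ at $p$ is complex conjugation. Therefore $p$ remains prime in $\Z[\lambda]$, while $p\Z[\zeta]$ is a product of three distinct primes, which are fixed by conjugation and permuted cyclically by $\sigma$. The completion $K$ of $L$ at one of these primes is the unramified quadratic extension of $\Q_p$, and its non-trivial automorphism extends complex conjugation. Let $R$ be the ring of integers of $K$. By the Chinese remainder theorem, the $\Z_p$-span of $\scO$ in $\Mat_3(K)$ contains every diagonal matrix over $R$. It also contains $2u$ and $2u^{-1}$, whose non-zero entries are units. Comparing ranks, we get
\begin{equation}
\label{eq: local}
    \scO \otimes \Z_p = \Mat_3(R)
    \qquad \text{and hence} \qquad
    \scO[1/p] \cap \Mat_3(R) = \scO.
\end{equation}

Equip $K^3$ with the Hermitian form $\langle x,y \rangle = x^*y$. The {\it dual} of an $R$-lattice $M \subset K^3$ is
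\begin{equation*}
    M^\# = \{ x \in K^3 : \langle x,y \rangle \in R \text{ for all } y \in M \}.
\end{equation*}
Call a lattice $M$ {\it self-dual} if $M^\# = M$, and call a lattice $P$ {\it almost self-dual} if $pP^\# \subseteq P \subseteq P^\#$ and $P^\#/P$ has dimension two over $R/pR = \F_{p^2}$. Let $\scT$ be the bipartite graph in which a self-dual lattice $M$ is joined to an almost self-dual lattice $P$ whenever $P \subset M$. This is the Bruhat--Tits building of the unitary group of $K^3$, and we use the following description of it.

\begin{theorem}[Bruhat and Tits; see~\cite{Tit79, EFMP23}]
\label{thm: tree}
    The graph $\scT$ is a tree in which every self-dual lattice has degree $p^3+1$ and every almost self-dual lattice has degree $p+1$.
\end{theorem}

The group
\begin{equation*}
    \Gamma = \{ \gamma \in \scO[1/p] : \gamma^*\gamma = I \}
\end{equation*}
preserves the Hermitian form, so it acts on $\scT$ and preserves both vertex classes. Our graphs will be quotients of $\scT$ by subgroups of $\Gamma$. To bound their order, we need to know that $\Gamma$ has boundedly many orbits on self-dual lattices. This is a case of the finiteness of class numbers, which we prove directly in order to show that the bound does not depend on $p$.

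\begin{lemma}
\label{lem: orbits}
    There is an absolute constant $h$ such that, for every admissible prime $p$, the group $\Gamma$ has at most $h$ orbits on the set of self-dual lattices.
\end{lemma}

\begin{proof}
    Let $M$ be self-dual and write $M = BR^3$ with $B \in \mathrm{GL}_3(K)$. Self-duality says that $B^*B \in \mathrm{GL}_3(R)$, so $\det B$ is a unit. Define
    \begin{equation*}
        \Lambda_M = \{ A \in \scO[1/p] : AR^3 \subseteq M \} = \scO[1/p] \cap B\Mat_3(R).
    \end{equation*}
    This is a right $\scO$-module, and $p^j\scO \subseteq \Lambda_M \subseteq p^{-j}\scO$ for some $j$. By~\eqref{eq: local}, its $p$-adic closure is $B\Mat_3(R)$, so $M$ is spanned over $R$ by the columns of the elements of $\Lambda_M$. Since $\det B$ is a unit,
    \begin{equation*}
        [\Lambda_M : p^j\scO] = [B\Mat_3(R) : p^j\Mat_3(R)] = [\Mat_3(R) : p^j\Mat_3(R)] = [\scO : p^j\scO].
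    \end{equation*}
    Thus $\Lambda_M$ is a lattice in $\Mat_3(\C)$ with the same covolume as $\scO$. Moreover, if $A_1, A_2 \in \Lambda_M$, then the entries of $A_1^*A_2$ are inner products of vectors in $M$, so $A_1^*A_2 \in \scO$ by~\eqref{eq: local}.

    By Minkowski's theorem, $\Lambda_M$ contains a non-zero matrix $A$ whose entries are bounded in absolute value by an absolute constant. By Lemma~\ref{lem: division}, $A$ is invertible in $\scD$. We associate with $M$ the pair
    \begin{equation*}
        (S, J) = (A^*A,\ A^*\Lambda_M).
    \end{equation*}
    The matrix $S$ is a bounded non-zero element of $\scO$, so it lies in a finite set which does not depend on $p$. The additive group $J$ satisfies $S\scO \subseteq J \subseteq \scO$, and $S\scO$ has finite index in $\scO$. The number of possible pairs is therefore at most an absolute constant $h$.

    It remains to show that two self-dual lattices $M$ and $M'$ with the same pair lie in the same orbit. Let $A$ and $A'$ be the matrices chosen for them and put $\gamma = A'A^{-1} \in \scD$. From $A^*A = (A')^*A'$, we get $\gamma^*\gamma = I$. We also have $\Lambda_M = (A^*)^{-1}J = AS^{-1}J$ and, similarly, $\Lambda_{M'} = A'S^{-1}J$, so $\gamma\Lambda_M = \Lambda_{M'}$. Inverting $p$ gives $\gamma\scO[1/p] = \scO[1/p]$, whence $\gamma \in \Gamma$. Taking the span of the columns gives $\gamma M = M'$.
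\end{proof}

The determinant of any $\gamma \in \Gamma$ is an element of $\Z[\lambda][1/p]$ of absolute value one. Since $p$ is prime in $\Z[\lambda]$, this determinant is $\pm 1$. Let $q \neq p$ be a second admissible prime and let $\mathfrak{q}$ be a prime of $\Z[\zeta]$ above $q$. Then $\Z[\zeta]/\mathfrak{q} = \F_{q^2}$, and complex conjugation reduces to the map $x \mapsto x^q$. Reduction modulo $\mathfrak{q}$ is therefore a homomorphism from $\Gamma$ to the group of unitary $3 \times 3$ matrices over $\F_{q^2}$ with determinant $\pm 1$. Its kernel $\Gamma(q)$ satisfies
\begin{equation}
\label{eq: index}
    [\Gamma : \Gamma(q)] \leq 2\,|\mathrm{SU}_3(q)| = 2q^3(q^2-1)(q^3+1) \leq 2q^8.
\end{equation}
The key estimate is that every non-trivial element of $\Gamma(q)$ moves every self-dual lattice a long way.

\begin{lemma}
\label{lem: displacement}
    Let $\gamma \in \Gamma(q)$ with $\gamma \neq I$ and let $M$ be a self-dual lattice. If $M$ and $\gamma M$ are at distance $2j \geq 0$ in $\scT$, then $q^3 \leq 6p^j$.
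\end{lemma}

\begin{proof}
    If two self-dual lattices $M_1$ and $M_2$ have a common neighbor $P$, then
    \begin{equation*}
        pM_2 \subseteq pP^\# \subseteq P \subseteq M_1.
    \end{equation*}
    Applying this $j$ times gives $p^j\gamma M \subseteq M$. Hence the trace $\tau$ of $\gamma$ satisfies $p^j\tau \in R$. As $\tau \in \Z[\lambda][1/p]$, it follows that $p^j\tau \in \Z[\lambda]$.

    Since $\det\gamma = \pm 1$ and $\gamma \equiv I \pmod{\mathfrak{q}}$, we have $\det\gamma = 1$. The second elementary symmetric function of the eigenvalues of $\gamma$ is then $\tr \gamma^{-1} = \tr \gamma^* = \bar\tau$. Therefore
    \begin{equation*}
        \det(\gamma - I) = \det\gamma - \bar\tau + \tau - 1 = \tau - \bar\tau,
    \end{equation*}
    and the number $\delta = p^j\det(\gamma-I)$ lies in $\Z[\lambda]$.

    Every entry of $\gamma - I$ is divisible by $\mathfrak{q}$, so $\delta$ is divisible by $\mathfrak{q}^3$. Because $q$ is prime in $\Z[\lambda]$ and unramified in $L$, this means that $\delta \in q^3\Z[\lambda]$. By Lemma~\ref{lem: division}, $\delta \neq 0$, so $|\delta| \geq q^3$. On the other hand, $\gamma$ is a complex unitary matrix, so $|\tau| \leq 3$ and $|\delta| \leq 6p^j$.
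\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
    There is an absolute constant $C_0$ such that, for every $x \geq 1$, the interval $(x, C_0x]$ contains at least two admissible primes. We may therefore choose an admissible prime $q \neq p$ with
    \begin{equation*}
        6p^g < q^3 \leq 6C_0^3\, p^g.
    \end{equation*}
    By Lemma~\ref{lem: displacement}, every non-trivial element of $\Gamma(q)$ moves each self-dual lattice a distance greater than $2g$. It therefore moves each almost self-dual lattice a distance greater than $2g-2 \geq 2$.

    Let $X$ and $Y$ be the sets of $\Gamma(q)$-orbits of self-dual and almost self-dual lattices, respectively. Let $G$ be the bipartite graph in which two orbits are joined if they have adjacent representatives. No two neighbors of a vertex of $\scT$ lie in the same orbit, so the projection from $\scT$ to $G$ is a bijection on each neighborhood. By Theorem~\ref{thm: tree}, the degrees in $X$ and $Y$ are $p^3+1$ and $p+1$.

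    A cycle of length $2j$ in $G$ lifts to a non-backtracking walk of length $2j$ in $\scT$ from some self-dual lattice $M$ to $\gamma M$, where $\gamma \in \Gamma(q)$. Since $\scT$ is a tree, these two lattices are at distance exactly $2j$. Hence $\gamma \neq I$ and $j > g$, so $G$ is $\scC_{2g}$-free. Finally, Lemma~\ref{lem: orbits} and~\eqref{eq: index} give
    \begin{equation*}
        |X| \leq h \cdot [\Gamma : \Gamma(q)] \leq 2hq^8 \leq 2h \cdot 6^{8/3} C_0^8 \cdot p^{8g/3}. \qedhere
    \end{equation*}
\end{proof}

\section{Concluding remarks}
\label{section: conclusion}

Since the constant in Theorem~\ref{thm: main} is absolute, we may also fix $p$ and let $g$ grow. Taking the neighborhoods of the vertices of $Y$ as edges, we obtain $r$-uniform $d$-regular hypergraphs with $r = p+1$, $d = p^3+1$, an arbitrarily large number $n$ of vertices and girth at least
\begin{equation*}
    \frac{3}{2} \cdot \frac{\log n}{\log((r-1)(d-1))} - O(1).
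\end{equation*}
In this regime, which was studied by Ellis and Linial~\cite{EL14}, the leading constant cannot exceed $2$, and the graphs of~\cite{LPS88, Mar88} give $4/3$ with $r = d$. The constant $9/8$ in Theorem~\ref{thm: hypergraph} arises as $\frac32 \cdot \frac34$. The second factor is the cost of cutting each edge into pieces of bounded size, which lowers the number of neighbors of a vertex from about $p^4$ to about $p^3$.

Our results fall well short of Conjecture~\ref{conj: girth}, which predicts that $9/8$ can be replaced by $2$. They also give nothing new for $\ex(n,C_{2k})$ itself, and leave open the question discussed in~\cite{CMP26} of whether $\ex(n,C_{2k}) = O(\ex(n,\scC_{2k}))$.

Finally, the proof of Theorem~\ref{thm: ramsey} places a complete bipartite graph on each neighborhood $N(x)$, so it does not apply to even cycles. It would be interesting to know whether there is some $\varepsilon > 0$ such that $r(C_\ell,K_t) = \Omega(t^{1+(1+\varepsilon)/\ell})$ for all large even $\ell$.

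\end{document}
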